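\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\title{The counterexamples to the Hodge conjecture\\ among K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

For a compact K\"ahler manifold $X$, put $Hdg^{2p}(X)=H^{2p}(X,\Q)\cap H^{p,p}(X)$. When $X$ is projective, the Hodge conjecture predicts that this space is spanned by classes of subvarieties, or equivalently by Chern classes of coherent sheaves. Without projectivity, the first formulation fails on complex tori \cite{zu}. The second one, which allows more classes, was disproved by Voisin \cite{vo}: a general $4$-dimensional torus of Weil type has $Hdg^4\neq0$, although $c_2(\cF)=0$ for each of its coherent sheaves $\cF$.

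The Lefschetz theorem on $(1,1)$-classes leaves no room for a counterexample in dimension at most $2$, and in dimension $3$ it leaves only the degree $4$. Projective threefolds are then handled by the hard Lefschetz theorem, but this requires a rational K\"ahler class. Hodge classes of degree $4$ on non-projective threefolds have been studied, in connection with the dual K\"ahler cone, by Oguiso and Peternell \cite{op} and by Lin \cite{lin}. These works leave open the following question.

{\it Which Hodge classes of a compact K\"ahler threefold are combinations of Chern classes of coherent sheaves, and on which threefolds are all of them obtained in this way?}

We answer it for all compact K\"ahler threefolds. Let $A(X)\subset Hdg^4(X)$ be the $\Q$-span of the classes $c_2(\cF)$, with $\cF$ coherent, and put
$$\delta(X)=\dim Hdg^4(X)/A(X).$$
The first result says that $A(X)$ can be computed with line bundles alone.

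\begin{theo}\label{gen} For every compact K\"ahler threefold $X$, the space $A(X)$ is spanned by the products $c_1(L)c_1(L')$, where $L,L'$ are line bundles on $X$, and by the classes $i_*c_1(L)$, where $i:D\to X$ is a morphism from a compact K\"ahler surface and $L$ is a line bundle on $D$.
\end{theo}

The second result computes $\delta(X)$. We write $a(X)$ for the algebraic dimension, $NS(X)=Hdg^2(X)$ and $\rho(X)=\dim NS(X)$. One construction is needed. Let $B$ be a smooth projective curve, $T=\C^2/\Lambda$ a complex torus and $\eta=(\eta_1,\eta_2)$ a pair of antiholomorphic $1$-forms on $B$. Let $Y_\eta$ be the manifold $B\times T$, with the complex structure for which the projection to $B$ and the closed forms $\zeta_k=dz_k+\eta_k$ are holomorphic. It is a principal $T$-bundle over $B$, with K\"ahler form $\omega_B+i\sum\zeta_k\wedge\overline\zeta_k$. Denoting by $\Pi\subset\C$ the set of periods of $dz_1\wedge dz_2$ on $H_2(T,\Q)$, we put
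$$P_\eta=\Big\{\phi\in Hom(J(B),T)\otimes\Q\ :\ \int_B(\eta_1\wedge\phi^*dz_2-\eta_2\wedge\phi^*dz_1)\in\Pi\Big\}.$$

\begin{theo}\label{class} The number $\delta$ is a bimeromorphic invariant of compact K\"ahler threefolds. It vanishes unless the threefold has a K\"ahler model $X$ of one of the following three types, and it is then given by the indicated formula.
\begin{enumerate}
\item $a(X)=2$, and $f:X\to S$ is an elliptic fibration over a smooth projective surface, whose $j$-invariant is a morphism $S\to\PP^1$, and which contracts only Moishezon surfaces to points. (Every threefold with $a=2$ has such a model.) Among the classes $s\in H^2(X,\Q)$ of degree $1$ on the fibres, choose one for which
$$N=N_s:=\{D\in NS(S)\ :\ s^{2,0}\cup f^*D=0\}$$
has maximal dimension. Let $N_0$ be spanned by those classes of irreducible curves which lie in $N$. Then
$$\delta(X)=\dim N/N_0.$$
If $j$ is not constant, let $p:S\to B$ be its Stein factorization and $m_b$ the number of components of $p^{-1}(b)$. Then the formula becomes
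\begin{equation}\label{st}
\delta(X)=\rho(S)-2-\sum_{b\in B}(m_b-1).
\end{equation}
\item $a(X)=1$, and $X$ is fibred over a curve in abelian surfaces on which all holomorphic $2$-forms of $X$ vanish. (This vanishing is automatic if the fibration is not isotrivial.) Then $\delta(X)$ is the codimension in $NS(X)$ of the span of the classes of divisors.
\item $a(X)=1$, and $X$ is bimeromorphic to $Y_\eta/\Gamma$, where $\Gamma$ is a finite group and $a(T)>0$. Then
$$\delta(X)=\dim P_\eta^\Gamma-\epsilon,$$
where $\epsilon$ is the rank of the restriction $NS(Y_\eta)\to NS(T)$. One has $\epsilon\leq1$, and $\epsilon=0$ if $T$ is abelian.
\end{enumerate}
\end{theo}

By the Shioda--Tate formula, (\ref{st}) is the Mordell--Weil rank of the Jacobian of the generic fibre of $p$, modulo its constant part. We shall see that each of the three types contains counterexamples. In particular, we can say exactly how much of Voisin's theorem survives in dimension $3$.

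\begin{theo}\label{ex} For every $r\geq0$ there is a compact K\"ahler threefold $X$ with $\dim Hdg^4(X)=r+1$, on which all the classes $c_2(\cF)$ are multiples of the class of a single curve. On the other hand, if $c_2(\cF)=0$ for every coherent sheaf on a compact K\"ahler threefold $X$, then $Hdg^4(X)=0$.
\end{theo}

The induction on the rank of a sheaf, combined with the Bogomolov inequality, is taken from \cite{vo}, where it is credited in part to \cite{bl}. There the discriminants of stable sheaves are forced to vanish. Here they need not vanish, and the main task is to locate them on the boundary of the dual K\"ahler cone. As in \cite{op} and \cite{lin}, the division into cases rests on Fujiki's classification \cite{f3}. The appendix answers a question of Lin, and explains why Theorem \ref{gen} stops at dimension $3$.

\section{A criterion for Chern classes to come from line bundles}

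Cohomology has rational coefficients unless otherwise stated, and we identify $H^4(X)$ with $H_2(X)$. A fibration is a surjective morphism with connected fibres. We shall often use the following consequence of the direct image theorem.

\medskip
$(*)$ {\it If $W$ is fibred over a projective manifold and a class in $NS(W)$ is ample on the general fibre, then $W$ is Moishezon.}
\medskip

For Chern classes of coherent sheaves and the Grothendieck--Riemann--Roch formula we refer to \cite{ott} and \cite{gr}. Since $c_2(L\oplus L')=c_1(L)c_1(L')$, the space $A(X)$ is also the span of the classes $ch_2(\cF)$. It is stable under pull-back. It is stable under push-forward by morphisms of threefolds as well: apply Riemann--Roch to $\cF-\det\cF-(rk\,\cF-1){\mathcal O}$, whose Chern character begins with $-c_2(\cF)$.

Let $R_0(X)$ be the span of the classes $i_*c_1(L)$ of Theorem \ref{gen}, and put
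$$R(X)=R_0(X)+NS(X)\cdot NS(X).$$
The space $R_0(X)$ is spanned by the classes of curves and by the $i_*NS(\tilde D)$, where $\tilde D$ is a desingularization of a surface contained in $X$. It is stable under push-forward, and it contains the product of the class of a divisor with any class in $NS(X)$. We call $\alpha\in Hdg^4(X)$ {\it positive} if $\alpha\cdot\omega\geq0$ for every K\"ahler class $\omega$.

\begin{prop}\label{crit} We have $R(X)\subset A(X)$, and $A(X)$ is spanned by $R(X)$ and by positive classes. In particular $A(X)=R(X)$ if all positive classes lie in $R(X)$.
\end{prop}
{\bf Proof.} If $i:D\to X$ is a morphism from a K\"ahler surface and ${\mathcal G}$ is a coherent sheaf of rank $r$ on $D$, then
$$ch_2(Ri_*{\mathcal G})=i_*\big(c_1({\mathcal G})+\tfrac r2(c_1(D)-i^*c_1(X))\big).$$
Comparing ${\mathcal G}=L$ with ${\mathcal G}={\mathcal O}_D$ gives $R(X)\subset A(X)$.

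A torsion sheaf has a finite filtration whose quotients $\cF$ are ${\mathcal O}_D$-modules, for reduced irreducible subspaces $D\neq X$. If $i:\tilde D\to X$ is a desingularization of $D$, then $\cF$ and $Ri_*(i^*\cF)$ differ, in the Grothendieck group, by sheaves with support of smaller dimension. By induction on this dimension and Riemann--Roch, the class $ch_2$ of a torsion sheaf lies in $R_0(X)$.

We continue by induction on the rank $r$. Since $ch_2$ is additive, we may replace $\cF$ by its bidual, and assume that it has no subsheaf of rank strictly between $0$ and $r$. It is then reflexive and stable for every K\"ahler class. The Bogomolov inequality of Bando and Siu \cite{bs} says that $c_1(\cF)^2-2r\,ch_2(\cF)$ is positive.
\cqfd

The next proposition allows us to change the model. For $\Gamma=\{1\}$, it shows that both $\delta$ and the property $A=R$ are bimeromorphically invariant.

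\begin{prop}\label{quot} Let $X,Y$ be compact K\"ahler threefolds, and assume that $X$ is bimeromorphic to $Y/\Gamma$ for a finite group $\Gamma\subset Aut(Y)$. Then
$$Hdg^4(X)/A(X)\cong(Hdg^4(Y)/A(Y))^\Gamma.$$
If moreover $A(Y)^\Gamma\subset R_0(Y)+NS(Y)^\Gamma\cdot NS(Y)^\Gamma$, then $A(X)=R(X)$.
\end{prop}
{\bf Proof.} Choose an equivariant K\"ahler modification $\mu:Y'\to Y$ such that $g:Y'\to X$ is holomorphic. The map $g_*:H^4(Y')^\Gamma\to H^4(X)$ has the section $g^*/|\Gamma|$. We check that its kernel consists of combinations of curves. There is a sequence of smooth blow-ups $W\to X$ which factors through $Y'/\Gamma$. The kernel of $H_2(W)\to H_2(X)$ consists of combinations of curves. Furthermore $H_2(W)$ surjects onto $H_2(Y'/\Gamma)=H_2(Y')^\Gamma$, because $Y'/\Gamma$ is a rational homology manifold. This proves the assertion. The same holds for $\mu_*:H^4(Y')\to H^4(Y)$. As pull-back and push-forward preserve $Hdg^4$ and $A$, the first statement follows.

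Curves and surfaces of $Y$ lift to $Y'$, so that $\mu_*^{-1}R_0(Y)=R_0(Y')$. Let $\alpha\in A(X)$. Applying the hypothesis to $\mu_*g^*\alpha$, we find
$$g^*\alpha\in R_0(Y')+NS(Y')^\Gamma\cdot NS(Y')^\Gamma.$$
For $\ell\in NS(Y')^\Gamma$, the class $\ell-g^*g_*\ell/|\Gamma|$ vanishes on the Zariski open set where $g$ is an \'etale $\Gamma$-covering, so it is a combination of divisors. Hence $g^*\alpha\in R_0(Y')+g^*(NS(X)\cdot NS(X))$, and we apply $g_*$.
\cqfd

We call a fibration $f:X\to S$ over a compact K\"ahler surface {\it neat} if the surfaces which it contracts to points are Moishezon. Every fibration $X_1\to S_1$ has a neat model. Indeed, by flattening \cite{hi}, the main component $X'$ of $X_1\times_{S_1}S$ is equidimensional over a suitable blow-up $S$ of $S_1$. Let $X$ be a K\"ahler resolution of $X'$. A surface contracted to a point by $X\to S$ is exceptional over $X'$, hence over the smooth threefold $X_1$, and is therefore Moishezon.

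We denote by $f:X^0\to S^0$ the restriction of $f$ over its set of regular values. A curve is {\it vertical} if $f$ contracts it.

\begin{lemm}\label{pull} Let $f:X\to S$ be neat. If $u\in H^2(X)$ is orthogonal to the vertical curves and $u_{|X^0}\in f^*H^2(S^0)$, then $u\in f^*H^2(S)$.
\end{lemm}
{\bf Proof.} Let $s\in H^2(X)$ have degree $1$ on the fibres. Then $u-f^*f_*(us)$ vanishes on $X^0$, so it is the class of a $\Q$-divisor $E$ lying over $S-S^0$. Let $C\subset S-S^0$ be an irreducible curve. By Zariski's lemma, applied over a disc transverse to $C$ at a general point, we can remove from $E$ all the components dominating $C$ by subtracting a multiple of $f^*C$. We may thus assume that $f(E)$ is finite.

The components of $E$ then have projective desingularizations, on which $[E]$ is numerically trivial, hence zero. So $[E]^2=0$. Let $\omega$ and $h$ be K\"ahler classes on $X$ and $S$. For the Lorentzian form $\int_X\omega vw$ on $H^{1,1}(X,\R)$, the class $[E]$ is isotropic and orthogonal to $f^*h$, which has positive square. Thus $[E]=0$.
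\cqfd

\section{The case of elliptic fibrations}\label{ell}

When $a(X)=2$, the algebraic reduction is an elliptic fibration \cite[Theorem 12.4]{ue}. Resolving the meromorphic function $j$ and passing to a neat model, we obtain $f:X\to S$ of type 1. Let $F\in H^4(X)$ be the class of a general fibre. By $(*)$ we have $NS(X)\subset F^\perp$. In particular, no surface of $X$ dominates $S$.

\begin{prop}\label{pell} There is a class $s\in H^2(X)$ with $s\cdot F=1$ such that $N=N_s$ has the following properties.
\begin{enumerate}
\item[(a)] $f_*Hdg^4(X)=N$.
\item[(b)] If $\alpha\in Hdg^4(X)$ and $f_*\alpha\in N_0$, then $\alpha\in R_0(X)$.
\item[(c)] Every pseudoeffective class in $N$ belongs to $N_0$.
\end{enumerate}
If $j$ is not constant, $N$ is the orthogonal of the class $G$ of a fibre of $p$.
\end{prop}

Let us first deduce Theorems \ref{gen} and \ref{class} for $X$. For any $s'$ of degree $1$ on the fibres and any $D\in N_{s'}$, the class $s'f^*D$ is a Hodge class with push-forward $D$. So (a) shows that $N_{s'}=N$ whenever $N_{s'}$ has maximal dimension.

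Next, $f_*A(X)\subset N_0$. Indeed, by Proposition \ref{crit}, $A(X)$ is spanned by classes $i_*c_1(L)$, by positive classes, and by the classes $-\ell^2$ with $\ell\in NS(X)$. A class of the first kind is pushed to a multiple of an irreducible curve, and this multiple lies in $N$ by (a). A class $\alpha$ of the second or third kind satisfies $f_*\alpha\cdot h\geq0$ for every very ample $h$. For $-\ell^2$ this is the Hodge index theorem on the preimage of a general curve of class $h$, since $\ell\cdot F=0$. Hence $f_*\alpha$ is pseudoeffective, and (c) applies.

Now (a) and (b) give $A(X)=R_0(X)$ and $Hdg^4(X)/A(X)\cong N/N_0$. If $j$ is not constant, $N_0$ is spanned by the components of the fibres of $p$. It has dimension $1+\sum(m_b-1)$, which gives (\ref{st}).

\medskip
{\bf Proof of Proposition \ref{pell}.} {\it Step 1: a polarized Hodge structure.} For $D\in NS(S)$ and $u,v\in F^\perp$, put
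$$q_D(u,v)=\int_Xuv\,f^*D.$$
Fix a very ample class $h$ and a general hyperplane section $H$ of class $h$. Then $Z=f^{-1}(H)$ is a smooth connected K\"ahler surface. Let $\Phi\in H^2(Z)$ be its fibre class. By the Hodge index theorem, the intersection form polarizes the Hodge structure $\Phi^\perp/\Q\Phi$. Let $M$ be the image of the restriction map
$$F^\perp\longrightarrow\Phi^\perp/\Q\Phi,\qquad u\mapsto[u].$$
It is polarized by $q_h$, hence semisimple, and the kernel of $u\mapsto[u]$ is the radical of $q_h$.

This radical is also the null space of the semipositive quadratic form
$$Q_h(u)=2q_h(u^{2,0},u^{0,2})-q_h(u^{1,1},u^{1,1}).$$
If $h'$ is very ample, so is $nh-h'$ for large $n$, whence $0\leq Q_{h'}\leq nQ_h$. Thus $q_{h'}$ descends to $M$, and by linearity so does every $q_D$. We define an endomorphism $\phi_D$ of the Hodge structure $M$ by $q_D(u,v)=q_h(\phi_Du,v)$.

\medskip
{\it Step 2: the kernel of $f_*:H^4(X)\to H^2(S)$ is spanned by $f^*h\cdot F^\perp$ and the vertical curves.} These classes clearly lie in the kernel. By duality, it suffices to show that a class $u\in H^2(X)$ orthogonal to them lies in $f^*H^2(S)$. We have $u\in F^\perp$ and $[u]=0$, so $u_{|Z}$ is a multiple of $\Phi$. Hence the Leray component of $u_{|X^0}$ in $H^1(S^0,R^1f_*\Q)$ vanishes on $H\cap S^0$. By the Lefschetz theorem for quasi-projective varieties, $\pi_1(H\cap S^0)\to\pi_1(S^0)$ is onto, so this component is zero. Thus $u_{|X^0}\in f^*H^2(S^0)$, and Lemma \ref{pull} applies.

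\medskip
{\it Step 3: the choice of $s$.} For $s\in H^2(X)$ with $s\cdot F=1$, let $W(s)\subset M$ be the smallest rational sub-Hodge structure whose complexification contains $[s^{2,0}]$. Choose $s$ with $\dim W(s)$ minimal, and put $\sigma=s^{2,0}$. We claim that, for an endomorphism $\phi$ of the Hodge structure $M$ and for $m\in M$,
\begin{equation}\label{min}
\phi[\sigma]=m^{2,0}\ \Longrightarrow\ \phi[\sigma]=0.
\end{equation}
Write $W(s)=W_1\oplus W_2$ as Hodge structures, with $W_1=W(s)\cap\ker\phi$. By semisimplicity there is a morphism $\psi:M\to W_2$ such that $\psi\phi$ is the identity on $W_2$. The component of $[\sigma]$ in $W_2\otimes\C$ is $\psi\phi[\sigma]=(\psi m)^{2,0}$. If $k\in F^\perp$ lifts $\psi m$, it follows that $W(s-k)\subset W_1$. By minimality $W_2=0$, which proves (\ref{min}).

Now let $\alpha\in Hdg^4(X)$ and $D=f_*\alpha$. By Step 2,
\begin{equation}\label{dec}
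\alpha=s\,f^*D-k\,f^*h+v,
\end{equation}
where $k\in F^\perp$ and $v$ is a combination of vertical curves. Pairing with $H^{0,2}(X)$, we get
\begin{equation}\label{hod}
\phi_D[\sigma]=[k]^{2,0}.
\end{equation}
By (\ref{min}), $\phi_D[\sigma]=0$. So $\sigma f^*D$ is orthogonal to $H^{0,2}(X)$, and it vanishes by Serre duality. Thus $f_*Hdg^4(X)\subset N_s$. The opposite inclusion was noted above, and (a) is proved.

\medskip
{\it Step 4: proof of (b).} If $f_*\alpha=0$, then (\ref{hod}) shows that $k_{|Z}\in NS(Z)$. As $kf^*h$ is the push-forward of $k_{|Z}$, formula (\ref{dec}) gives $\alpha\in R_0(X)$. It remains to see that $N_0\subset f_*R_0(X)$.

To a holomorphic $2$-form $\sigma'$ on $X$ we attach the class $\xi_{\sigma'}\in NS(S)\otimes\R$ defined by $\xi_{\sigma'}\cdot D=q_D(\sigma',\overline{\sigma'})$. If $C\subset S$ is an irreducible curve and $f^*C=\sum a_iD_i$, then
$$\xi_{\sigma'}\cdot C=\sum a_i\int_{\tilde D_i}\sigma'\wedge\overline{\sigma'}.$$
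So $\xi_{\sigma'}$ is nef. Put $\xi=\xi_\sigma$; clearly $N\subset\xi^\perp$. If $\xi\cdot C=0$, then $\sigma$ vanishes on each $\tilde D_i$, which means that $s_{|\tilde D_i}\in NS(\tilde D_i)$. Hence $sf^*C\in R_0(X)$, and this class has push-forward $C$. This proves (b). It also proves that
\begin{equation}\label{eff}
\text{every effective $\Q$-divisor orthogonal to $\xi$ has its class in $N_0$.}
\end{equation}

{\it Step 5: the class $\xi$ is not zero.} Over a small ball $U\subset S^0$ with coordinates $t_1,t_2$, the fibration is $(\C\times U)/(\Z+\tau(t)\Z)$. A holomorphic $2$-form on $X$ can be written there as
$$\sigma'=dz\wedge\theta+c\,dt_1\wedge dt_2.$$
Here $\theta$, the contraction of $\sigma'$ with $\partial/\partial z$, is a holomorphic $1$-form on $U$, because the fibres are compact. Integrating the closed form $\sigma'$ along the two families of circles $[0,1]$ and $[0,\tau]$, we find that $\theta$ and $\tau\theta$ are closed. Hence
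\begin{equation}\label{fol}
d\tau\wedge\theta=0.
\end{equation}
Integration along the fibres gives, for any smooth $(1,1)$-form $\beta$ on $S$,
\begin{equation}\label{fib}
\int_X\sigma'\wedge\overline{\sigma'}\wedge f^*\beta=\int_{S^0}2\,{\rm Im}\,\tau\cdot i\theta\wedge\overline\theta\wedge\beta.
\end{equation}

Suppose that $\xi=0$. By (\ref{fib}) the form $\theta$ attached to $\sigma$ vanishes, so that $\sigma=f^*\nu$ on $X^0$, for a holomorphic $2$-form $\nu$ on $S^0$. If $\omega$ is a K\"ahler form of volume $1$ on the fibres, the closed $(2,0)$-current $f_*(\sigma\wedge\omega)$ extends $\nu$ holomorphically to $S$. The $(2,0)$-component of $f_*(s^2)$ is then $2f_*(\sigma s^{1,1})=2\nu$. So $s-\frac12f^*f_*(s^2)$ lies in $NS(X)$. It has degree $1$ on the fibres, which is impossible.

\medskip
{\it Step 6: proof of (c).} Assume first that $j$ is not constant. Take for $\beta$ the pull-back of an area form on $B$. Then (\ref{fol}) and (\ref{fib}) give $\xi_{\sigma'}\cdot G=0$ for every $\sigma'$. By the Hodge index theorem, every $\xi_{\sigma'}$ is a multiple of $G$. So for $D\in G^\perp$ the Hermitian form $q_D$ vanishes on $H^{2,0}(X)$, and $D\in N$. Conversely $N\subset\xi^\perp=G^\perp$, since $\xi\neq0$. This proves the last assertion of the proposition.

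Now let $j$ be arbitrary, and let $D\in N$ be pseudoeffective. Write its Zariski decomposition \cite{fuj} as $D=D^++D^-$, where $D^+$ is a nef rational class and $D^-$ is an effective $\Q$-divisor. Both are orthogonal to the nef class $\xi$. By (\ref{eff}) it suffices to show that $D^+$ is the class of an effective $\Q$-divisor, and we may assume $D^+\neq0$. If $j$ is not constant, $D^+$ is a positive multiple of $G$ by the Hodge index theorem, and we are done.

If $j$ is constant, we can take $\tau$ constant, and the form $\theta\neq0$ attached to $\sigma$ is well defined up to a root of unity. It becomes single-valued on a finite \'etale covering of $S^0$. Complete this covering to a generically finite morphism $\pi:S'\to S$, with $S'$ smooth and projective. Formula (\ref{fib}) also holds on a resolution of the main component of $X\times_SS'$. Taking for $\beta$ a K\"ahler form on $S'$, we see that $\theta$ is $L^2$, hence holomorphic on $S'$. Taking for $\beta$ a representative of $\pi^*D^+$, we get
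$$[i\theta\wedge\overline\theta]\cdot\pi^*D^+=0.$$
These two nonzero nef classes are therefore proportional, and $\theta\cup\pi^*D^+=0$.

It follows that the kernel of $\cup\,\pi^*D^+:H^1(S')\to H^3(S')$ is a nonzero rational sub-Hodge structure. It equals $e^*H^1(J)$ for a nonconstant morphism $e$ from $S'$ to a quotient $J$ of its Albanese variety. Let $H_J$ be a general hyperplane section of $J$. The divisor $e^*H_J$ is effective, nef and nonzero. It is orthogonal to $\pi^*D^+$, because $H^2(J)=\bigwedge^2H^1(J)$. By the Hodge index theorem once more, $D^+$ is a positive multiple of $\pi_*e^*H_J$.
\cqfd

\section{The case of fibrations in tori}\label{tor}

In this section $a(X)=1$ and $f:X\to B$ is a fibration over a curve, whose general fibre is a torus. After blowing up, we assume that all fibres have simple normal crossing support. Let $G\in H^2(X)$ be the class of a fibre. Let $K'\subset H^2(X)$ be the kernel of the restriction to a smooth fibre, and $K\subset K'$ the space of classes which vanish on every component of every fibre. Then
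$$V:=K^\perp\subset H^4(X)$$
is the sum of the Gysin images of the spaces $H^2(D)$, where $D$ runs over these components.

\begin{lemm}\label{vert} We have $K\cdot K\subset V$. Every positive class $\alpha$ with $\alpha\cdot G=0$ lies in $V$.
\end{lemm}
{\bf Proof.} A class on $X$ which vanishes on the components of a fibre vanishes on the fibre itself (\cite[III, 8.2.7]{de}, and \cite{f2} for the K\"ahler case). So $K$ is the first step of the Leray filtration of $H^2(X)$. This filtration is multiplicative and $B$ has real dimension $2$, hence $K\cdot K\cdot K=0$. This is the first assertion.

By \cite{dp}, a positive class $\alpha$ is represented by a closed positive current $\Theta$ of bidimension $(1,1)$. If $\alpha\cdot G=0$, the positive measure $\Theta\wedge f^*\omega_B$ vanishes. By the Cauchy--Schwarz inequality, $\Theta\wedge f^*\beta=0$ for every $1$-form $\beta$ on $B$. Thus $(\chi\circ f)\Theta$ is closed for every smooth function $\chi$ on $B$. A partition of unity writes $\Theta$ as a sum of closed currents, each with compact support in the preimage of a small disc. A class $k\in K$ is exact on these preimages, so $\alpha\cdot k=0$.
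\cqfd

\begin{lemm}\label{ns} Assume that $Hdg^4(X)\subset G^\perp$ and that the Hodge structure $K'/\Q G$ is semisimple. Then $NS(X)\subset K'$, and all irreducible curves and surfaces of $X$ lie in fibres.
\end{lemm}
{\bf Proof.} Suppose that $\ell\in NS(X)-K'$. Since $\ell^2\cdot G=0$, the restriction of $\ell$ to a general fibre $X_b$ is a Hermitian form of rank $1$. It is thus pulled back from an elliptic quotient $X_b/E_b$. The translates of the curves $E_b$ fill an open subset of a $2$-dimensional component of the cycle space of $X$, and this component is compact \cite{f1}. We obtain a K\"ahler elliptic surface $\Sigma\to B$ and a meromorphic map $g:X\dashrightarrow\Sigma$ over $B$, which induces the quotient maps on the general fibres. We make $g$ holomorphic by blowing up centres contained in fibres. This only adds to $K'$ a direct summand of type $(1,1)$.

Let $G_0\in H^2(\Sigma)$ be the fibre class. The injection $g^*:G_0^\perp/\Q G_0\to K'/\Q G$ has a retraction $r$ which is a morphism of Hodge structures. Choose $s\in H^2(\Sigma)$ with $g^*s-\ell\in K'$, and lift $r(g^*s-\ell)$ to $k\in G_0^\perp$. As $(g^*s-\ell)^{2,0}=g^*s^{2,0}$, we have $k^{2,0}=s^{2,0}$. So $s-k$ lies in $NS(\Sigma)$, and it has nonzero degree on the fibres. By $(*)$, $\Sigma$ is Moishezon, which contradicts $a(X)=1$.

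Finally, a curve dominating $B$ would not be orthogonal to $G$, and a surface dominating $B$ would not have its class in $K'$.
\cqfd

We now treat type 2. The relation between Hodge classes of nonzero degree over $B$ and projectivity, which enters the proof, is studied in \cite{lin}; we give a direct argument for what we need.

\begin{prop}\label{pab} Assume that all holomorphic $2$-forms of $X$ vanish on the general fibre. Then $A(X)=R_0(X)=V$, and $\delta(X)$ is the codimension in $NS(X)$ of the span of the classes of divisors.
\end{prop}
{\bf Proof.} If $\sum m_DD$ is a fibre and $\sigma$ is a holomorphic $2$-form, then $\sum m_D\int_D\sigma\wedge\overline\sigma=0$. Hence $H^{2,0}(X)\subset K\otimes\C$, and $V$ consists of Hodge classes. Choose $\lambda\in H^2(X)$ such that $\omega=\lambda^{1,1}$ is a K\"ahler class. It restricts to a rational K\"ahler class on each component $D$, so $D$ is projective and $H^2(D)$ is semisimple. Therefore $V\subset R_0(X)$.

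Let $\Delta\subset K'$ be spanned by the components of the fibres. We claim that
\begin{equation}\label{kk}
K'=K+\Delta,\qquad K\cap\Delta=\Q G.
\end{equation}
By Zariski's lemma, the kernel of the matrix $(D\cdot D'\cdot\lambda)$, indexed by the components of one fibre, is spanned by that fibre. This gives the second equality. It also shows that for $u\in K'$ there is $E\in\Delta$ with $(u-E)\cdot D\cdot\lambda=0$ for all $D$. The class $(u-E)_{|D}$ is then primitive of type $(1,1)$. Since $\sum m_D\int_D(u-E)^2=(u-E)^2\cdot G=0$, the Hodge index theorem gives $u-E\in K$.

Consider the rational form $q(k,k')=\int_X\lambda kk'$ on $K$. By Lemma \ref{vert} it equals $\int_X\omega kk'$, since $\lambda-\omega\in K\otimes\R$. The space $K$ is orthogonal to the nonzero isotropic class $G$, so the Hodge--Riemann relations show that $q$ polarizes $K/\Q G$. By (\ref{kk}), $K'/\Q G$ is semisimple.

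Next we show that $Hdg^4(X)\subset G^\perp$. Otherwise there is a Hodge class $\alpha$ with $\alpha\cdot G=\lambda^2\cdot G$. The linear form $\alpha-\lambda^2$ on $K/\Q G$ equals $2q(k,\cdot)$ for some $k\in K$. Put $\lambda'=\lambda+k$. Then
$$\alpha-\lambda'^2=(\alpha-\lambda^2-2\lambda k)-k^2\in V,$$
so $\lambda'^2$ is a Hodge class. With $\sigma=\lambda'^{\,2,0}$, we get, using Lemma \ref{vert} again,
$$0=\int_X\lambda'^2\,\overline\sigma=2\int_X\lambda'^{\,1,1}\sigma\overline\sigma=2\int_X\omega\,\sigma\overline\sigma.$$
Thus $\sigma=0$, and $\lambda'\in NS(X)$ is ample on the fibres. This contradicts $(*)$.

Lemma \ref{ns} now applies. It gives $R_0(X)\subset V$, and shows that $\Delta$ is the span of all divisors. Together with (\ref{kk}) and Lemma \ref{vert}, it gives $NS(X)\cdot NS(X)\subset V$. Positive classes also lie in $V$. By Proposition \ref{crit}, $A(X)=R_0(X)=V$.

As $V$ is of type $(2,2)$, the quotient $Hdg^4(X)/V$ is the space of Hodge classes of $H^4(X)/V=K^*$. These all vanish on $G$, so $q$ identifies them with the Hodge classes of $K/\Q G$. By (\ref{kk}), these form the space $(NS(X)\cap K)/\Q G\cong NS(X)/\Delta$.
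\cqfd

Note that the quotient of $NS(X)$ by the divisors is unchanged by blowing up, so the formula holds on every model.

The remaining fibrations reduce to the bundles $Y_\eta$. This is a classical argument (compare \cite{f3} and \cite{ca}), which we give in the form needed later.

\begin{lemm}\label{iso} Let $X_1\to B_1$ be a fibration of a K\"ahler threefold over a curve, equivariant under a finite group $\Gamma_1$. Assume that the general fibre is bimeromorphic to a torus, and that some holomorphic $2$-form $\sigma$ of $X_1$ does not vanish on it. Then these tori are all isomorphic, and $X_1/\Gamma_1$ is bimeromorphic to a finite quotient $Y_\eta/\Gamma$.
\end{lemm}
{\bf Proof.} The space $H^{1,0}$ of a general fibre is the kernel of the cup-product with the flat class $\sigma$, so it is locally constant. The tori are thus isomorphic to a fixed $T=\C^2/\Lambda$. The monodromy preserves $\Lambda$, the complex structure and the metric given by a K\"ahler class, hence it is finite.

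Choose a ramified covering $B\to B_1$, Galois over $B_1/\Gamma_1$, which kills the monodromy, and whose ramification indices over each singular fibre are divisible by the multiplicities of its components. Let $\Gamma$ be the group of pairs in $\Gamma_1\times Gal(B/(B_1/\Gamma_1))$ whose two members induce the same automorphism of $B_1$. It acts on $X_1\times_{B_1}B$ with quotient $X_1/\Gamma_1$.

Let $X_2$ be a K\"ahler resolution of this fibre product. Every fibre of $X_2\to B$ has a reduced component, so the sequence
$$\Lambda\to H_1(X_2,\Z)\to H_1(B,\Z)\to0$$
is exact. The first map is injective by the invariant cycle theorem \cite[II, 4.1.1]{de}, whose proof applies to K\"ahler manifolds. Thus $Alb(X_2)$ is an extension of $J(B)$ by $T$, and
$$X_2\to Y:=B\times_{J(B)}Alb(X_2)$$
is bimeromorphic. The group $\Gamma$ acts on $B$ and, by affine maps, on $Alb(X_2)$. So it acts holomorphically on $Y$.

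A splitting of the lattices identifies $Alb(X_2)$ with $J(B)\times T$ as a real torus. The form $dz_k$ extends to a holomorphic form $dz_k+\eta_k$, where $\eta_k$ is a constant form on $J(B)$, which can be taken antiholomorphic. Hence $Y=Y_\eta$.
\cqfd

\begin{prop}\label{pbun} Let $X$ be bimeromorphic to $Y_\eta/\Gamma$, with $a(X)=1$. Then $A(X)=R(X)$. If $a(T)=0$, then $\delta(X)=0$. If $a(T)>0$, then $\delta(X)$ and $\epsilon$ are as stated in Theorem \ref{class}.
\end{prop}
{\bf Proof.} Put $Y=Y_\eta$. The projection $Y\to B$ is the algebraic reduction, so $\Gamma$ preserves it. We use the notation $G,K,V$ for this fibration; here $K=K'$ and $V=H_2(T)$. The space $V_0=V\cap Hdg^4(Y)$ is the Gysin image of $NS(T)$, so it lies in $R_0(Y)$.

By the K\"unneth formula, a class $\alpha\in H_2(Y)$ has three components
$$d\in H_2(B)=\Q,\qquad\phi\in H^1(B,\Lambda\otimes\Q),\qquad v\in H_2(T).$$
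As $\Lambda\subset\C^2$, we may view $\phi$ as a pair $(\phi_1,\phi_2)$ of complex harmonic forms on $B$. We normalize Poincar\'e duality so that $\langle\phi,\beta\wedge dz_k\rangle=\int_B\beta\wedge\phi_k$. The space $H^{2,0}(Y)$ is spanned by $\zeta_1\wedge\zeta_2$ and the forms $\beta\wedge\zeta_k$, with $\beta\in H^{1,0}(B)$. The class $\alpha$ is orthogonal to the latter forms if and only if
\begin{equation}\label{c1}
\phi^{0,1}+d\cdot\eta=0.
\end{equation}
For $d=0$, this says that $\phi$ is the differential of an element of $Hom(J(B),T)\otimes\Q$. The orthogonality to $\zeta_1\wedge\zeta_2$ then reads
$$\int_B(\eta_1\wedge\phi_2-\eta_2\wedge\phi_1)+\int_vdz_1\wedge dz_2=0.$$
The natural isomorphism $G^\perp/V\cong H^1(B,\Lambda\otimes\Q)$, which is $\Gamma$-equivariant, therefore induces
\begin{equation}\label{pp}
(Hdg^4(Y)\cap G^\perp)/V_0\cong P_\eta.
\end{equation}

Suppose that some Hodge class has $d\neq0$. By (\ref{c1}), $n\eta=\psi^{0,1}$ for some $n>0$ and some $\psi\in H^1(B,\Lambda)$. The $\C^2$-valued form $n\,dz+\psi$ is then holomorphic on $Y$, with periods in $\Lambda$. It defines a finite morphism $Y\to B\times T$. This forces $a(T)=0$, and provides a curve of $Y$ which dominates $B$.

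If $a(T)=0$, then $Hom(J(B),T)=0$. So $Hdg^4(Y)$ is spanned by $V_0$ and possibly one curve, and Proposition \ref{quot} concludes. From now on $a(T)>0$. Then $Hdg^4(Y)\subset G^\perp$. Thus all curves lie in fibres, positive classes lie in $V_0$ by Lemma \ref{vert}, and $A(Y)=R(Y)$.

If $T$ is abelian, $K/\Q G=H^1(B)\otimes H^1(T)$ is semisimple. Lemmas \ref{vert} and \ref{ns} give $\epsilon=0$ and
\begin{equation}\label{av}
A(Y)=V_0.
\end{equation}

Assume finally that $a(T)=1$. Then $T$ has a unique subtorus $E$ of dimension $1$, and its irreducible curves are the translates of $E$. Let $g:Y\to\Sigma=Y/E$ be the quotient map. The surface $\Sigma$ is not Moishezon, so $NS(\Sigma)$ has degree zero on the fibres of $\Sigma\to B$. A surface of $Y$ dominating $B$ would be the preimage of a curve of $\Sigma$ dominating $B$. So there is none, and $R_0(Y)=V_0$.

For $\ell\in NS(Y)$, the class $\ell_{|T}$ has square zero, so it is a multiple of $[E]$. Thus $\epsilon\leq1$. If $\epsilon=0$, then (\ref{av}) holds by Lemma \ref{vert}. If $\epsilon=1$, averaging provides $\ell_0\in NS(Y)^\Gamma$ with restriction $[E]$, and $NS(Y)=\Q\ell_0\oplus(NS(Y)\cap K)$.

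Denote by $t(\ell)$ the K\"unneth component of $\ell$ in $H^1(B)\otimes H^1(T)$. Note that the kernel of $\cup[E]:H^1(T)\to H^3(T)$ is $H^1(T/E)$. For $\ell\in NS(Y)\cap K$, the class $t(\ell)$ is a Hodge class. It lies in $H^1(B)\otimes H^1(T/E)$, because $H^1(T/E)$ is the only nonzero polarizable sub-Hodge structure of $H^1(T)$. Hence $t(\ell)[E]=0$, which means that $\ell\ell_0\in V_0$. On the other hand, the image of $\ell_0^2$ in $G^\perp/V$ is $2t(\ell_0)[E]$. If it vanished, $\ell_0$ would be the pull-back of a class of $NS(\Sigma)$ with nonzero degree on the fibres. Therefore
$$A(Y)=V_0\oplus\Q\ell_0^2.$$
In all cases, the result follows from (\ref{pp}) and Proposition \ref{quot}.
\cqfd

\section{Completing the classification}

We prove Theorems \ref{gen} and \ref{class}. By Proposition \ref{quot} we are free to choose the model. If $a(X)=3$, then $X$ is projective, and the hard Lefschetz theorem gives $Hdg^4(X)=h\cdot NS(X)$ for an ample class $h$. The case $a(X)=2$ was treated in Section \ref{ell}.

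For $a(X)\leq1$ we use Fujiki's classification \cite{f3}, in the form stated in \cite[\S2]{lin}. It is given there with the possible exception of simple non-Kummer threefolds. These do not exist, by the abundance theorem for K\"ahler threefolds (\cite{chp}, \cite{do}; see \cite[\S1.2]{lin}). The result is that $X$ is bimeromorphic to one of the following, where $\Gamma$ denotes a finite group:
\begin{enumerate}
\item[(i)] a K\"ahler threefold fibred over a K\"ahler surface, with general fibre $\PP^1$;
\item[(ii)] $(S\times B)/\Gamma$, where $S$ is a non-algebraic K\"ahler surface and $B$ is a curve;
\item[(iii)] a K\"ahler threefold fibred over a curve, with general fibre an abelian surface;
\item[(iv)] the quotient by $\Gamma$ of an equivariant smooth isotrivial fibration in non-algebraic $2$-dimensional tori over a curve;
\item[(v)] $T/\Gamma$, where $T$ is a $3$-dimensional torus.
\end{enumerate}

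In case (i), take a neat model $f:X\to S$. As $R^1f_*\Q=0$ on $S^0$, Lemma \ref{pull} shows that every class orthogonal to the vertical curves lies in $f^*H^2(S)$. Dually, these curves span the kernel of $f_*$ on $H^4(X)$. For $\alpha\in Hdg^4(X)$, the class $\alpha-\frac12c_1(X)f^*f_*\alpha$ lies in this kernel. So $Hdg^4(X)=R(X)$.

In case (ii) we have $a(S)=0$, since $a(X)\leq1$. Thus $Alb(S)$ is either trivial or a $2$-dimensional torus without curves, and $H_1(S)\otimes H_1(B)$ contains no nonzero Hodge class. So $Hdg^4(S\times B)$ is spanned by $[B]$ and the Gysin image of $NS(S)$, and equals $R_0(S\times B)$.

In case (v), let $\alpha\in\bigwedge^2H_1(T)$ be a $\Gamma$-invariant Hodge class, viewed as a morphism $H^1(T)\to H_1(T)$. Its image is $H_1(T')$ for a subtorus $T'$, and $\alpha$ is a Hodge class of $H_2(T')$. If $T'\neq T$, then $\alpha\in R_0(T)$. Otherwise the inverse of $\alpha$ is a class $\ell\in NS(T)^\Gamma$, and a symplectic basis shows that $\ell^2$ is a nonzero multiple of $\alpha$.

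In these three cases Proposition \ref{quot} gives $\delta(X)=0$ and $A(X)=R(X)$.

In case (iii), either Proposition \ref{pab} applies, or Lemma \ref{iso} and Proposition \ref{pbun} do. The second alternative occurs only for isotrivial fibrations.

In case (iv), pass to an equivariant K\"ahler model of the fibration. Some holomorphic $2$-form does not vanish on the general fibre, for otherwise a rational class close to a K\"ahler class would be ample on that fibre. So Lemma \ref{iso} and Proposition \ref{pbun} apply. Theorems \ref{gen} and \ref{class} are proved.
\cqfd

\section{Constructing examples}

{\bf Proof of Theorem \ref{ex}.} Threefolds of the three types are covered by curves, and this property is bimeromorphically invariant. So if $\delta(X)>0$, then $X$ contains a curve and $A(X)\neq0$. This proves the second assertion.

For the first, let $T$ be an abelian surface with $End(T)=\Z$, and let $B\subset T^{r+1}$ be a smooth complete intersection curve of ample divisors. Then $J(B)$ is isogenous to $T^m\times J'$, with $m>r$ and $Hom(J',T)=0$. The space ${\mathcal H}=Hom(J(B),T)\otimes\Q$ has the $m$ projections as a basis, so ${\mathcal H}\otimes\C$ injects into $H^{1,0}(B)^2$. The pairing
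$$\langle\eta,\phi\rangle=\int_B(\eta_1\wedge\phi_2-\eta_2\wedge\phi_1)$$
between $H^{0,1}(B)^2$ and $H^{1,0}(B)^2$ is perfect.

Fix a subspace $P\subset{\mathcal H}$ of dimension $r$. Each $\phi\in{\mathcal H}-P$ defines a nonzero linear form on the annihilator $P^\perp$. As ${\mathcal H}$ and $\Pi$ are countable, a very general $\eta\in P^\perp$ satisfies $P_\eta=P$. Such an $\eta$ is moreover not the $(0,1)$-part of a class in $H^1(B,\Lambda\otimes\Q)$.

Let $X=Y_\eta$. By (\ref{c1}), all its Hodge classes have $d=0$, so $X$ is not projective. If $a(X)$ were $2$, the elliptic fibres of the algebraic reduction would map nontrivially into the fibres of $X\to B$. This is impossible because $T$ is simple. So $a(X)=1$. By (\ref{av}), $A(X)\cong NS(T)$ is spanned by one curve contained in a fibre, and by (\ref{pp}), $\delta(X)=r$.
\cqfd

These examples are of type 3. The other two types also occur.

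\begin{coro}\label{prod} Let $\Sigma\to C$ be a non-projective K\"ahler elliptic surface with nonconstant $j$-invariant. For every smooth projective curve $C'$,
$$\delta(\Sigma\times C')=rk\,Hom(J(C),J(C')).$$
\end{coro}
Indeed, formula (\ref{st}) applies to $S=C\times C'$ and gives $\rho(S)-2$. Such surfaces $\Sigma$ exist over every curve $C$: take a non-torsion Tate--Shafarevich twist of a Jacobian elliptic surface with $p_g>0$ and nonconstant $j$-invariant.
\cqfd

For type 2, let $\Sigma_1$ be a K3 surface with Picard lattice $\langle0\rangle\oplus\langle-4\rangle$. It is non-projective and elliptic, with irreducible fibres. Let $\Sigma_2$ be a non-projective elliptic K3 surface with $24$ nodal fibres. Identify the two bases so that the discriminants are disjoint. Then $X=\Sigma_1\times_{\PP^1}\Sigma_2$ is a non-projective K\"ahler threefold, and $X\to\PP^1$ is not isotrivial.

The two factors of a very general fibre are not isogenous, because $j_2$ has a pole where $j_1$ is finite. If $a(X)$ were $2$, the fibres of the algebraic reduction would therefore be those of one of the projections $X\to\Sigma_i$, and $\Sigma_i$ would be projective. So $X$ is of type 2. Its fibres are irreducible and are its only surfaces, whence $\delta(X)=\rho(X)-1\geq1$.

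\section{Appendix}

Lin asks in \cite[\S1.4]{lin} whether a Hodge class of degree $4$ on a K\"ahler threefold, which vanishes outside a possibly reducible surface, must be the Gysin image of a Hodge class on a desingularization of that surface.

\begin{coro} The answer is negative on every threefold of type 1 with $\delta(X)>0$.
\end{coro}
Indeed, by (\ref{dec}) every class in $Hdg^4(X)$ vanishes outside the preimage of some curve of $S$, whereas the Gysin images in question lie in $R_0(X)=A(X)$.
\cqfd

\begin{rema}{\rm In dimension $4$, Chern classes are no longer generated by line bundles on desingularized subvarieties. Take a very general pair of K3 surfaces $S_1,S_2$ related by a non-integral rational Hodge isometry of cyclic type, in the sense of Buskin \cite{bu}. His construction shows that this isometry, viewed in $H^2(S_1)\otimes H^2(S_2)$, is a combination of Chern classes of coherent sheaves on $S_1\times S_2$. But $NS(S_1\times S_2)=0$. Moreover the $S_i$ are simply connected, contain no curves and are not isomorphic, so the only proper subvarieties of the product are the points and the fibres of the two projections. We make no claim about the value of $\delta$ for general K\"ahler manifolds of dimension at least $4$.}
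\end{rema}

\end{document}
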